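\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.35cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem,float}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{\bf\Large Tur\'an densities of complete hypergraphs of large uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every integer $R\ge1$, we show that there is a constant $\mu_R$ such that the complete $r$-graph on $r+R$ vertices has Tur\'an density $1-(\mu_R+o(1))/\binom{r+R}{R}$ as $r\to\infty$.
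For $R=1$ we prove that $\mu_1<1.89$.
This improves Pikhurko's constant $4.911$ and shows that de Caen's bound is sharp up to a factor less than two.
We also show that, for even $r$, the maximum density of an $r$-uniform cocycle is $1-(\nu+o(1))/r$ for a constant $\nu<5.2$, and that $\pi(K_7^6)\ge 787/1024$.
\end{abstract}

\section{Introduction}

An \emph{$r$-graph} on a vertex set $V$ is a family of $r$-element subsets of $V$, called \emph{edges}.
For an $r$-graph $F$, the \emph{Tur\'an number} $\mathrm{ex}(n,F)$ is the largest size of an $r$-graph on $n$ vertices with no copy of $F$.
Katona, Nemetz and Simonovits~\cite{KNS} showed that $\mathrm{ex}(n,F)/\binom nr$ has a limit, the \emph{Tur\'an density} $\pi(F)$.
We write $K_s^r$ for the complete $r$-graph on $s$ vertices and put
\[
t(s,r)\coloneqq 1-\pi(K_s^r).
\]

Tur\'an~\cite{Tur} determined $t(s,2)$ and asked for $t(s,r)$ when $r\ge3$.
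Already the value of $t(4,3)$ is unknown; see the surveys~\cite{dC94,Kee,Sid95}.
One of the main directions in this problem is the behaviour of $t(r+R,r)$ when $R$ is fixed and $r$ is large.

Double counting gives $t(r+R,r)\ge1/\binom{r+R}{R}$.
De Caen~\cite{dC83} sharpened this, obtaining in particular $t(r+1,r)\ge1/r$, and the later improvements~\cite{CL,LZ} affect only lower-order terms.
In the other direction, Kim and Roush~\cite{KR}, Frankl and R\"odl~\cite{FR}, and Sidorenko~\cite{Sid97} gave successively better bounds of the form $t(r+1,r)=O(\log r/r)$.
De Caen~\cite{dC94} conjectured that $r\cdot t(r+1,r)\to\infty$.
Pikhurko~\cite{Pik} disproved this by showing that $t(r+R,r)=O_R(r^{-R})$ for every $R$, and that
\[
t(r+1,r)\le \frac{4.911}{r+1}\qquad\text{for all large }r.
\]
To our knowledge, this is the best upper bound so far, and it was not known for any $R$ whether $r^R\,t(r+R,r)$ converges.

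Our first theorem settles the question of convergence.

\begin{theorem}\label{thm:limit}
For every integer $R\ge1$, there is a constant $\mu_R\in[1,\infty)$ such that
\[
\pi(K_{r+R}^r)=1-\frac{\mu_R+o(1)}{\binom{r+R}{R}}\qquad\text{as }r\to\infty.
\]
\end{theorem}

We do not determine $\mu_R$.
For $R=1$, however, we bring the two bounds within a factor of two.

\begin{theorem}\label{thm:constant}
We have $\mu_1<1.89$.
In particular, $1-1.89/r\le\pi(K_{r+1}^r)\le1-1/r$ for all sufficiently large $r$.
\end{theorem}

The remaining results concern a parity version of the problem.
An $r$-graph is a \emph{cocycle} if every $r+1$ vertices span an even number of edges.
For even $r$ a cocycle is $K_{r+1}^r$-free, and we let $1-\tau(r)$ be the limit, as $n\to\infty$, of the maximum density of an $r$-uniform cocycle on $n$ vertices.
Thus $t(r+1,r)\le\tau(r)$.
The basic example is the complete odd-bipartite $r$-graph, whose edges meet each part of a fixed bipartition in an odd number of vertices.
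Denser examples are due to Giraud~\cite{Gir}, who showed that $\tau(4)\le5/16$, and to de Caen, Kreher and Wiseman~\cite{dCKW}, who showed that $\tau(r)\le1/4+2^{-r}$.

The proof of Theorem~\ref{thm:constant} needs new constructions in small uniformities, and these are cocycles.

\begin{theorem}\label{thm:small}
We have $\tau(6)\le237/1024$, $\tau(8)<0.1915$, $\tau(10)<0.1746$ and $\tau(12)<0.1669$.
\end{theorem}

In particular, $t(7,6)<0.2315$.
The best earlier bound that we know of is $17/64=0.265625$, from~\cite{dCKW}.

Kalai~\cite{Kal} conjectured that, for even $r$, the Tur\'an number of $K_{r+1}^r$ is attained by a cocycle.
This would give $\tau(r)=t(r+1,r)$.
Our last theorem shows that these two quantities agree up to an absolute constant factor.

\begin{theorem}\label{thm:cocycle}
As $r\to\infty$ through the even integers, $r\cdot\tau(r)$ tends to a limit $\nu$ with $\mu_1\le\nu<5.2$.
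\end{theorem}

Vertex labels and complements also appear in the work of Chen, Hou, Liu, Zhang and Zhao~\cite{CHLZZ} on $4$-uniform tight cycles.
They describe the complete odd-bipartite $4$-graph by vertex labels in $\F_2$, and they analyse it on a small set $S$ by recording each edge through its complement in $S$ and using the linear relations that hold there.
We use labels and complements to construct hypergraphs.
If the labels are random vectors in $\F_q^r$, then a typical $(r+1)$-set $S$ satisfies exactly one linear relation, up to scaling, and $S\setminus\{v\}$ is dependent precisely when $v$ has coefficient zero in it.
For $q\approx r/\lambda$, the number of such vertices $v$ is approximately Poisson with mean $\lambda$.
Each of these dependent $r$-sets determines the support of the relation, so choosing one of them is an instance of Tur\'an's problem in \emph{bounded} uniformity.
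We handle the bounded instances by replacing the two parts of the odd-bipartite construction with $24$ parts.

Vector labels over finite fields were used earlier by Ellis, Ivan and Leader~\cite{EIL}, who took the independent sets as edges in order to avoid daisies.
The recursion that deals with the sets missed by our construction (Lemma~\ref{lem:recursion}) is Pikhurko's~\cite{Pik}, and a related recursion for covering codes appears in~\cite{LRSY}.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} sets up notation and three elementary tools.
Theorem~\ref{thm:limit} is proved in Section~\ref{sec:limit}, Theorems~\ref{thm:constant} and~\ref{thm:small} in Section~\ref{sec:constant}, and Theorem~\ref{thm:cocycle} in Section~\ref{sec:cocycle}.
We close with some remarks in Section~\ref{sec:remarks}.

\section{Preliminaries}\label{sec:prelim}

Write $[n]\coloneqq\{1,\dots,n\}$.
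Vertex sets are sets of integers, and the \emph{first $m$ vertices} of a set are its $m$ smallest elements.
For a hypergraph $H$, let $\one_H$ be its indicator function and let $H[S]$ be the family of its edges contained in $S$.
The \emph{density} of an $r$-graph $H$ on $n$ vertices is $|H|/\binom nr$.
Throughout, $P_\lambda$ is a Poisson random variable with mean $\lambda$.

We work with the complements of $K_s^r$-free $r$-graphs.
A \emph{Tur\'an $(s,r)$-system} is an $r$-graph in which every $s$-set of vertices contains an edge.
For even $r$, an \emph{odd $r$-system} is an $r$-graph in which every $(r+1)$-set contains an odd number of edges; the complete $r$-graph is an example.
The numbers $t(s,r)$ and $\tau(r)$ are the limits of the minimum densities of these two kinds of systems.
We use this as the definition also for $r\le1$, so that $t(s,0)=t(s,1)=\tau(0)=1$.

The limiting densities are available on every finite vertex set.

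\begin{fact}\label{fact:random}
On every finite set $V$ there is a random Tur\'an $(s,r)$-system in which each $r$-set is an edge with probability at most $t(s,r)$.
For even $r$, the same holds for odd $r$-systems and $\tau(r)$.
\end{fact}

\begin{proof}
Put $s=r+1$ in the second case.
If $|V|<s$, take the empty $r$-graph.
Both properties pass to induced subgraphs, so averaging shows that the minimum density is non-decreasing in $|V|$ for $|V|\ge s$.
It is therefore at most its limit.
Apply a uniformly random permutation of $V$ to a minimum system.
\end{proof}

For an $r$-graph $H$ and $m\ge r$, the \emph{lift} $H^{\uparrow m}$ consists of the $m$-sets whose first $r$ vertices form an edge of $H$.
The next lemma records what lifting preserves.

\begin{lemma}\label{lem:lift}
Let $H$ be an $r$-graph and let $m\ge r$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $S$ is an $(m+R)$-set whose first $r+R$ vertices contain an edge of $H$, then $S$ contains an edge of $H^{\uparrow m}$.
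\item If $S=\{x_1<\dots<x_{m+1}\}$, then
\[
|H^{\uparrow m}[S]|=|H[\{x_1,\dots,x_{r+1}\}]|+(m-r)\,\one_H(\{x_1,\dots,x_r\}).
\]
\end{enumerate}
Consequently, $t(r+R,r)$ is non-increasing in $r$, and $\tau(r)$ is non-increasing along the even integers.
\end{lemma}

\begin{proof}
For (i), let $Y$ consist of the first $r+R$ vertices of $S$, and let $e\in H[Y]$.
Then $e\cup(S\setminus Y)\in H^{\uparrow m}$.

For (ii), let $Y\coloneqq\{x_1,\dots,x_{r+1}\}$.
The first $r$ vertices of $S\setminus\{x_i\}$ form $Y\setminus\{x_i\}$ if $i\le r+1$, and they form $Y\setminus\{x_{r+1}\}$ for each of the other $m-r$ values of $i$.

Monotonicity follows by lifting the random systems of Fact~\ref{fact:random}.
\end{proof}

We will solve the following recurrence twice.

\begin{lemma}\label{lem:solve}
Let $R\ge1$, $c>0$ and $a\in(0,1)$, and put $\beta\coloneqq1-a^{1/(R+1)}$.
Let $(x_r)_{r\in I}$ be non-negative reals indexed by an infinite set $I$ of positive integers.
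Suppose that for each large $r\in I$ there is $r'\in I$ with $r'=(1-\beta+o(1))r$ and
\[
x_r\le\frac{c+o(1)}{(\beta r)^R}+(a+o(1))\,x_{r'}.
\]
Then $\limsup r^Rx_r\le c/\beta^{R+1}$.
\end{lemma}

\begin{proof}
Put $y_r\coloneqq r^Rx_r$.
Since $a(1-\beta)^{-R}=1-\beta$, we have $y_r\le c\beta^{-R}+o(1)+(1-\beta+o(1))y_{r'}$.
For large $r$ we have $r'<r$ and the coefficient of $y_{r'}$ is at most $1-\beta/2$, so $(y_r)$ is bounded by induction.
Hence $L\coloneqq\limsup y_r$ is finite and satisfies $L\le c\beta^{-R}+(1-\beta)L$.
\end{proof}

\section{Proof of Theorem~\ref{thm:limit}}\label{sec:limit}

The main result of this section bounds the problem in large uniformity by a Poisson average of the same problem over all uniformities.

\begin{proposition}\label{prop:main}
For every integer $R\ge1$ and every real $\lambda>0$,
\[
\limsup_{r\to\infty}\ r^R\,t(r+R,r)\ \le\
\frac{\lambda^R\,\E\bigl[t(P_\lambda+R,P_\lambda)\bigr]}{\bigl(1-\PP(P_\lambda<R)^{1/(R+1)}\bigr)^{R+1}}.
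\]
\end{proposition}

\subsection{Hypergraphs from circuits}\label{sec:circuits}

Fix $R$ and $\lambda$, and let $k$ be large.
By the prime number theorem, we can choose a prime $q=q(k)$ with $k/q\to\lambda$.
Put $D\coloneqq k+R-1$.
Give the vertices $v\in[n]$ independent, uniformly random labels $\chi(v)\in\F_q^D$.
A set $C\subseteq[n]$ is a \emph{circuit} if the family $(\chi(v))_{v\in C}$ is linearly dependent and each of its proper subfamilies is independent.

Suppose that, for every $C\subseteq[n]$ with $1\le|C|\le k$, we are given a random $(k-|C|)$-graph $\mathcal T_C$ on $[n]\setminus C$ which is independent of the labels.
Define the $k$-graph
\begin{equation}\label{eq:G}
\mathcal G\coloneqq\bigl\{C\cup f\colon C\text{ is a circuit},\ |C|\le k,\ f\in\mathcal T_C\bigr\}.
\end{equation}

The next lemma contains the two estimates needed for $\mathcal G$.
Here and below, $o(1)$ refers to $k\to\infty$ and is uniform in $n$.

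\begin{lemma}\label{lem:circuits}
Let $\theta$ and $\omega$ be fixed functions from the non-negative integers to $[0,1]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that, for every $j$ and every $C$ with $|C|=k-j$, each $j$-set is an edge of $\mathcal T_C$ with probability at most $\theta(j)$.
Then each $k$-set is an edge of $\mathcal G$ with probability at most $\bigl(\lambda^R\,\E[\theta(P_\lambda)]+o(1)\bigr)k^{-R}$.
\item For every $(k+R)$-set $S$,
\[
\sum_{\varnothing\ne C\subseteq S}\PP(C\text{ is a circuit})\,\omega(|S\setminus C|)\le\E[\omega(P_\lambda)]+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If an $m$-set is a circuit, then its last label is a linear combination of the other $m-1$ labels with all coefficients non-zero.
There are at most $(q-1)^{m-1}$ such combinations, so
\begin{equation}\label{eq:circuit}
\PP(\text{a given $m$-set is a circuit})\le(q-1)^{m-1}q^{-(k+R-1)}.
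\end{equation}
By \eqref{eq:circuit} and a union bound over $C$, a given $k$-set is an edge of $\mathcal G$ with probability at most
\[
\sum_{j=0}^{k}\binom kj(q-1)^{k-j-1}q^{-(k+R-1)}\,\theta(j)
=\frac{q^{1-R}}{q-1}\,\E\bigl[\theta(\Bin(k,1/q))\bigr].
\]
Similarly, the sum in (ii) is at most
\[
\sum_{i=0}^{k+R}\binom{k+R}{i}(q-1)^{k+R-i-1}q^{-(k+R-1)}\,\omega(i)
=\frac{q}{q-1}\,\E\bigl[\omega(\Bin(k+R,1/q))\bigr].
\]
Both binomial variables converge to $P_\lambda$ in total variation, and $q^{1-R}/(q-1)=(1+o(1))(\lambda/k)^R$.
This proves both parts.
\end{proof}

\subsection{Covering the remaining sets}

The $k$-graph $\mathcal G$ will have no edge in some of the $(k+R)$-sets.
Pikhurko's recursion~\cite{Pik} repairs this at the cost of raising the uniformity.
He applied it to a binomial random $k$-graph; we include the short proof in the form that we need.

\begin{lemma}\label{lem:recursion}
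Let $r\ge k+R$.
Suppose that for every $n$ there is a random $k$-graph $\mathcal G$ on $[n]$ in which each $k$-set is an edge with probability at most $p$, and each $(k+R)$-set contains no edge with probability at most $a$.
Then
\[
t(r+R,r)\le p+a\cdot t(r-k,r-k-R).
\]
\end{lemma}

\begin{proof}
Put $t'\coloneqq t(r-k,r-k-R)$.
For each $(k+R)$-set $Y\subseteq[n]$, use Fact~\ref{fact:random} to fix a Tur\'an $(r-k,r-k-R)$-system $\mathcal F_Y$ on the vertices larger than $\max Y$, with at most $t'\binom{n-\max Y}{r-k-R}$ edges.
Let
\[
\mathcal H\coloneqq\mathcal G^{\uparrow r}\cup\{Y\cup f\colon\mathcal G[Y]=\varnothing,\ f\in\mathcal F_Y\}.
\]

Let $S$ be an $(r+R)$-set, and let $Y$ consist of its first $k+R$ vertices.
If $\mathcal G[Y]\ne\varnothing$, then $S$ contains an edge of $\mathcal G^{\uparrow r}$ by Lemma~\ref{lem:lift}(i).
Otherwise, the $(r-k)$-set $S\setminus Y$ contains some $f\in\mathcal F_Y$, and $Y\cup f\in\mathcal H$.
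So $\mathcal H$ is always a Tur\'an $(r+R,r)$-system.
Since $\sum_Y\binom{n-\max Y}{r-k-R}=\binom nr$, its expected density is at most $p+at'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $c\coloneqq\lambda^R\,\E[t(P_\lambda+R,P_\lambda)]$ and $a\coloneqq\PP(P_\lambda<R)$.
For $|C|=k-j$, let $\mathcal T_C$ be the random Tur\'an $(j+R,j)$-system on $[n]\setminus C$ given by Fact~\ref{fact:random}, and define $\mathcal G$ by \eqref{eq:G}.
By Lemma~\ref{lem:circuits}(i), each $k$-set is an edge of $\mathcal G$ with probability at most $(c+o(1))k^{-R}$.

Let $S$ be a $(k+R)$-set.
Since $|S|>D$, it contains a circuit $C$.
If $|S\setminus C|\ge R$, then $|C|=k-j$ for some $j\ge0$, and the $(j+R)$-set $S\setminus C$ contains an edge of $\mathcal T_C$.
In this case $S$ contains an edge of $\mathcal G$.
Hence $\mathcal G[S]$ can be empty only if $S$ contains a circuit $C$ with $|S\setminus C|<R$.
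By Lemma~\ref{lem:circuits}(ii), applied to the indicator function of $\{0,\dots,R-1\}$, this has probability at most $a+o(1)$.

Now let $\beta\coloneqq1-a^{1/(R+1)}$.
For large $r$, put $k\coloneqq\lfloor\beta r\rfloor$ and $r'\coloneqq r-k-R$.
Lemma~\ref{lem:recursion} gives
\[
t(r+R,r)\le\frac{c+o(1)}{(\beta r)^R}+(a+o(1))\,t(r'+R,r'),
\]
and the proposition follows from Lemma~\ref{lem:solve}.
\end{proof}

\subsection{Convergence}

When $\lambda$ is large, the denominator in Proposition~\ref{prop:main} is close to $1$ and $P_\lambda$ is concentrated.
A good system in one large uniformity therefore gives almost equally good systems in all sufficiently large uniformities.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $L^-$ and $L^+$ be the lower and upper limits of $r^R\,t(r+R,r)$.
Double counting gives $L^-\ge R!$, and Proposition~\ref{prop:main} gives $L^+<\infty$.

Fix $\varepsilon>0$.
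Let $m\to\infty$ along a sequence on which $m^R\,t(m+R,m)\to L^-$, and put $\lambda\coloneqq(1+\varepsilon)m$.
By Chernoff's inequality, $\PP(P_\lambda<m)\le e^{-\kappa m}$ for some $\kappa=\kappa(\varepsilon)>0$.
The monotonicity in Lemma~\ref{lem:lift} gives
\[
\lambda^R\,\E[t(P_\lambda+R,P_\lambda)]\le(1+\varepsilon)^Rm^R\bigl(t(m+R,m)+e^{-\kappa m}\bigr)\longrightarrow(1+\varepsilon)^RL^-.
\]
Also $\PP(P_\lambda<R)\to0$.
Proposition~\ref{prop:main} holds for each of these values of $\lambda$, so $L^+\le(1+\varepsilon)^RL^-$.
Since $\varepsilon$ is arbitrary, $L^+=L^-$, and the theorem holds with $\mu_R\coloneqq L^-/R!$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:constant} and~\ref{thm:small}}\label{sec:constant}

\subsection{Parity constructions with many parts}

Given a labelling $\chi\colon[n]\to[m]$ and a set $S\subseteq[n]$, let $O(S)$ be the set of labels that occur an odd number of times on $S$.
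Note that $|O(S)|\equiv|S|\pmod2$.
For uniformly random labels, let $p_r(s)$ be the probability that a given $r$-set $e$ has $|O(e)|=s$.
The following lemma transfers odd systems from the set of labels to the set of vertices.

\begin{lemma}\label{lem:pullback}
For each even $s$ with $0\le s\le m$, let $H_s$ be an odd $s$-system on $[m]$ of density at most $h_s$.
Then $\tau(r)\le\sum_{s\text{ even}}p_r(s)h_s$ for every even $r$.
\end{lemma}

\begin{proof}
Put $H\coloneqq\bigcup_sH_s$, choose $\chi$ uniformly at random, and let $\mathcal H$ consist of the $r$-sets $e\subseteq[n]$ with $O(e)\in H$.
Let $S$ be an $(r+1)$-set on which the label $i$ occurs $n_i$ times.
Deleting a vertex with label $i$ changes $O(S)$ to $O(S)\triangle\{i\}$.
Hence
\[
|\mathcal H[S]|=\sum_{i\in[m]}n_i\,\one_H\bigl(O(S)\triangle\{i\}\bigr)
\equiv\sum_{i\in O(S)}\one_H\bigl(O(S)\setminus\{i\}\bigr)\equiv1\pmod2,
\]
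because $|O(S)|$ is odd and $H_{|O(S)|-1}$ is an odd system.
So $\mathcal H$ is an odd $r$-system.
Conditioned on $|O(e)|=s$, the set $O(e)$ is uniformly distributed over the $s$-subsets of $[m]$.
The expected density of $\mathcal H$ is therefore at most $\sum_sp_r(s)h_s$.
\end{proof}

For $m=2$, $H_0=\{\varnothing\}$ and $H_2=\varnothing$, this is the complement of the complete odd-bipartite $r$-graph.
We take $m=24$, where two classical objects exist (see~\cite{vLW}): a Hadamard matrix of order $12$, and the Steiner system $S(5,8,24)$.
The latter is a family of $759$ subsets of $[24]$ of size $8$, called \emph{octads}, such that every $5$-set lies in exactly one octad.

\begin{lemma}\label{lem:24}
On $24$ vertices there are odd $s$-systems of density at most $h_s$, where
\[
h_0=1,\qquad h_2=\frac{11}{23},\qquad h_4=\frac{45}{161},\qquad\text{and}\qquad h_s=\frac3{19}\quad\text{for even }s\ge6.
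\]
\end{lemma}

\begin{proof}
Take $H_0\coloneqq\{\varnothing\}$, and let $H_2$ be the union of two disjoint cliques of order $12$.
Its density is $132/276=11/23$.

For $H_4$ we use Giraud's construction~\cite{Gir}.
The vertices are the rows and the columns of a $\pm1$ matrix.
The edges are the sets of four rows, the sets of four columns, and the sets of two rows and two columns whose four entries have product $+1$.
Five rows span five edges, and four rows with one column span one edge.
Three rows and two columns determine three products, and these multiply to $+1$, so an odd number of them equal $+1$.
The remaining cases are symmetric, so this is an odd $4$-system.
In a Hadamard matrix of order $12$, any two rows agree in exactly six columns.
The number of edges is then $2\binom{12}4+\binom{12}2\cdot2\binom62=2970$, and the density is $2970/10626=45/161$.

Let $H_6$ consist of the $6$-sets contained in an octad.
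Each $5$-set lies in three of them, so the density is $3/19$.
Two edges inside a $7$-set share five vertices and hence lie in the same octad.
Thus a $7$-set contains seven edges if it lies in an octad, and at most one edge otherwise.
The number of $7$-sets containing an edge is therefore
\[
759\left(\binom87+\binom86\cdot16\right)=346104=\binom{24}7.
\]
So every $7$-set contains one or seven edges.

For even $s\ge8$, permute the vertices of $H_6$ at random and take the lift to uniformity $s$.
By Lemma~\ref{lem:lift}(ii) this is an odd $s$-system, and its expected density is $3/19$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:small}}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Lemmas~\ref{lem:pullback} and~\ref{lem:24}, for every even $r$ we have
\begin{equation}\label{eq:tau}
\tau(r)\le\frac3{19}+\frac{16}{19}\,p_r(0)+\frac{140}{437}\,p_r(2)+\frac{372}{3059}\,p_r(4).
\end{equation}
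The probabilities are determined by $p_0(0)=1$, $p_0(s)=0$ for $s\ne0$, and
\[
p_{r+1}(s)=\frac{25-s}{24}\,p_r(s-1)+\frac{s+1}{24}\,p_r(s+1).
\]
For $r=6$ this gives $24^5\bigl(p_6(0),p_6(2),p_6(4)\bigr)=(7936,\,516488,\,3400320)$.
The right-hand side of \eqref{eq:tau} is then $1842912/24^5=237/1024$.
For the other three values of $r$ we obtain the following numbers, all rounded up.
\[
\begin{array}{c|ccc|c}
r & p_r(0) & p_r(2) & p_r(4) & \text{right-hand side of \eqref{eq:tau}}\\ \hline
8 & 0.00027 & 0.02247 & 0.21486 & 0.19146\\
10 & 0.00009 & 0.00910 & 0.11233 & 0.17455\\
12 & 0.00004 & 0.00420 & 0.06263 & 0.16690
\end{array}
\]
With one more decimal place, the last entry is at most $0.166892$.
This proves the theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:constant}}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Two disjoint cliques give $t(3,2)\le\tau(2)\le1/2$, and Tur\'an's construction gives $t(4,3)\le4/9$ (see~\cite{Kee}).
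Giraud's construction with a large random square matrix gives $t(5,4)\le\tau(4)\le\frac2{16}+\frac6{16}\cdot\frac12=\frac5{16}$.
Together with Theorem~\ref{thm:small} and the monotonicity in Lemma~\ref{lem:lift}, these yield the upper bounds on $t(j+1,j)$ in the following table.
The probabilities are rounded up.
\begin{equation}\label{eq:table}
\begin{array}{c|cccccccc}
j & 0,1 & 2 & 3 & 4,5 & 6,7 & 8,9 & 10,11 & \ge12\\ \hline
\PP(P_7\text{ in this range}) & .00730 & .02235 & .05213 & .21895 & .29801 & .23179 & .11616 & .05335\\
t(j+1,j)\le & 1 & 1/2 & 4/9 & 5/16 & .2315 & .1915 & .1746 & .1669
\end{array}
\end{equation}
Hence $\E[t(P_7+1,P_7)]<0.2527$.
Proposition~\ref{prop:main} with $R=1$ and $\lambda=7$ now gives
\[
\mu_1\le\frac{7\cdot0.2527}{(1-e^{-7/2})^2}<\frac{1.7689}{0.9405}<1.89.
\]
The bound $\pi(K_{r+1}^r)\le1-1/r$ is due to de Caen~\cite{dC83}.
\end{proof}

\section{Proof of Theorem~\ref{thm:cocycle}}\label{sec:cocycle}

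We first need a version of Lemma~\ref{lem:recursion} that keeps track of parity.
The calculation in its proof is the Leibniz rule for the simplicial cup product, written out in terms of sets.

\begin{lemma}\label{lem:odd-recursion}
Let $k$ and $r$ be even, with $2\le k<r$.
Suppose that for every $n$ there is a random $k$-graph $\mathcal G$ on $[n]$ in which each $k$-set is an edge with probability at most $p$, and each $(k+1)$-set contains an even number of edges with probability at most $a$.
Then $\tau(r)\le p+a\cdot\tau(r-k)$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the family of $(k+1)$-sets that contain an even number of edges of $\mathcal G$.
Let $\mathcal F$ be a random odd $(r-k)$-system on $[n]$ as in Fact~\ref{fact:random}, independent of $\mathcal G$.
Let $\mathcal B$ consist of the $r$-sets $\{y_1<\dots<y_r\}$ with
\[
\{y_1,\dots,y_{k+1}\}\in\mathcal A\qquad\text{and}\qquad\{y_{k+1},\dots,y_r\}\in\mathcal F.
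\]
The symmetric difference $\mathcal G^{\uparrow r}\triangle\mathcal B$ has expected density at most $p+a\,\tau(r-k)$.
It remains to check that it is an odd $r$-system.
All congruences below are modulo $2$.

Fix $S=\{x_1<\dots<x_{r+1}\}$, and put
\[
Y\coloneqq\{x_1,\dots,x_{k+1}\},\qquad Y^+\coloneqq Y\cup\{x_{k+2}\},\qquad Z\coloneqq\{x_{k+1},\dots,x_{r+1}\}.
\]
Since $r-k$ is even, Lemma~\ref{lem:lift}(ii) gives $|\mathcal G^{\uparrow r}[S]|\equiv|\mathcal G[Y]|\equiv1+\one_{\mathcal A}(Y)$.
Each edge of $\mathcal G[Y^+]$ lies in exactly two $(k+1)$-subsets of $Y^+$, so
\[
\sum_{i=1}^{k+2}\one_{\mathcal A}(Y^+\setminus\{x_i\})\equiv(k+2)+2|\mathcal G[Y^+]|\equiv0.
\]
The term with $i=k+2$ is $\one_{\mathcal A}(Y)$.
It follows that
\begin{align*}
|\mathcal B[S]|
&=\one_{\mathcal F}(Z\setminus\{x_{k+1}\})\sum_{i=1}^{k+1}\one_{\mathcal A}(Y^+\setminus\{x_i\})
+\one_{\mathcal A}(Y)\sum_{i=k+2}^{r+1}\one_{\mathcal F}(Z\setminus\{x_i\})\\
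&\equiv\one_{\mathcal A}(Y)\,|\mathcal F[Z]|\equiv\one_{\mathcal A}(Y).
\end{align*}
Thus $S$ contains an odd number of edges of $\mathcal G^{\uparrow r}\triangle\mathcal B$.
\end{proof}

The next proposition is the counterpart of Proposition~\ref{prop:main}.
Define
\[
\theta(j)\coloneqq\tau\bigl(2\lfloor j/2\rfloor\bigr)
\qquad\text{and}\qquad
\omega(i)\coloneqq
\begin{cases}
1 & \text{if }i=0,\\
0 & \text{if }i\text{ is odd},\\
\tau(i-2) & \text{if }i\ge2\text{ is even}.
\end{cases}
\]

\begin{proposition}\label{prop:odd}
For every $\lambda>0$,
\[
\limsup_{r\to\infty,\ r\text{ even}}\ r\cdot\tau(r)\le\frac{\lambda\,\E[\theta(P_\lambda)]}{\bigl(1-\sqrt{\E[\omega(P_\lambda)]}\bigr)^2}.
\]
\end{proposition}

\begin{proof}
Put $c\coloneqq\lambda\,\E[\theta(P_\lambda)]$ and $a\coloneqq\E[\omega(P_\lambda)]\in(0,1)$.
We use the construction of Section~\ref{sec:circuits} with $R=1$, so the labels lie in $\F_q^k$.
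Let $|C|=k-j$.
If $j$ is even, let $\mathcal T_C$ be a random odd $j$-system on $[n]\setminus C$ from Fact~\ref{fact:random}.
If $j$ is odd, let $\mathcal T_C$ be the lift to uniformity $j$ of such a random odd $(j-1)$-system.
In both cases each $j$-set is an edge with probability at most $\theta(j)$.
By Lemma~\ref{lem:lift}(ii), each $(j+1)$-subset of $[n]\setminus C$ contains an even number of edges of $\mathcal T_C$ with probability at most $\omega(j+1)$.

Define $\mathcal G$ by \eqref{eq:G}.
By Lemma~\ref{lem:circuits}(i), each $k$-set is an edge with probability at most $(c+o(1))/k$.

Let $S$ be a $(k+1)$-set.
The probability that all its labels lie in one hyperplane is at most $\frac{q^k-1}{q-1}\,q^{-(k+1)}=o(1)$.
Otherwise the linear relations among these labels form a one-dimensional space, so $S$ contains exactly one circuit $C$.
If $C\ne S$, then the edges of $\mathcal G[S]$ are exactly the sets $C\cup f$ with $f\in\mathcal T_C[S\setminus C]$.
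Since $\mathcal T_C$ is independent of the labels and $\omega(0)=1$, we obtain
\[
\PP\bigl(|\mathcal G[S]|\text{ is even}\bigr)\le o(1)+\sum_{\varnothing\ne C\subseteq S}\PP(C\text{ is a circuit})\,\omega(|S\setminus C|)\le a+o(1),
\]
where the last step is Lemma~\ref{lem:circuits}(ii).

Let $\beta\coloneqq1-\sqrt a$.
For large even $r$, apply Lemma~\ref{lem:odd-recursion} with $k\coloneqq2\lfloor\beta r/2\rfloor$.
This gives $\tau(r)\le(c+o(1))/(\beta r)+(a+o(1))\tau(r-k)$, and Lemma~\ref{lem:solve} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
Let $L^-$ and $L^+$ be the lower and upper limits of $r\cdot\tau(r)$ along the even integers.
Then $L^-\ge\mu_1$, since $\tau(r)\ge t(r+1,r)$.

We first take $\lambda=7$.
The upper bounds in \eqref{eq:table} also hold for $\theta(j)$, except that $4/9$ must be replaced by $1/2$.
Hence $\E[\theta(P_7)]<0.2556$.
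The probabilities that $P_7$ equals $0,2,4,6,8$, and that it is even and at least $10$, give
\[
\E[\omega(P_7)]\le0.00092+0.02235+\frac{0.09123}{2}+\frac{5\cdot0.14901}{16}+0.13038\cdot0.2315+0.1062\cdot0.1915<\frac16.
\]
By Proposition~\ref{prop:odd}, we have $L^+\le7\cdot0.2556/(1-6^{-1/2})^2<5.2$.

Now fix $\varepsilon>0$.
Let $m\to\infty$ along even integers with $m\,\tau(m)\to L^-$, and put $\lambda\coloneqq(1+\varepsilon)m$.
By monotonicity, both $\E[\theta(P_\lambda)]$ and $\E[\omega(P_\lambda)]$ are at most $\tau(m)+\PP(P_\lambda<m+2)$.
The last probability is exponentially small in $m$, and $\tau(m)\to0$.
Proposition~\ref{prop:odd} therefore gives $L^+\le(1+\varepsilon)L^-$.
Since $\varepsilon$ is arbitrary, $L^+=L^-$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

If we use only the trivial bound $t(j+1,j)\le1$, then Proposition~\ref{prop:main} gives
\[
\mu_1\le\min_{\lambda>0}\frac{\lambda}{(1-e^{-\lambda/2})^2}=4.910\ldots,
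\]
which is Pikhurko's constant.
The whole improvement thus comes from thinning the dependent sets by systems of small uniformity.
Any improvement of an entry in \eqref{eq:table} lowers the bound on $\mu_1$.
The odd uniformities $5$, $7$ and $9$ are natural candidates, since there we merely lift a system from the preceding even uniformity.

The exact value of $\mu_1$ remains open, and we cannot decide whether $\mu_1=1$.
Kalai's conjecture would imply $\nu=\mu_1$, and this is open as well.
Table~\ref{tab:summary} compares our upper bounds with those that follow from de Caen's inequality.

\begin{table}[H]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ccc}
\toprule
Quantity & lower bound from~\cite{dC83} & upper bound\\
\midrule
$t(7,6)$ & $1/6$ & $237/1024=0.231445\ldots$\\
$t(9,8)$ & $1/8$ & $0.1915$\\
$t(11,10)$ & $1/10$ & $0.1746$\\
$\mu_1$ & $1$ & $1.89$\\
$\nu$ & $1$ & $5.2$\\
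\bottomrule
\end{tabular}
\caption{The upper bounds of Theorems~\ref{thm:constant}--\ref{thm:cocycle}. The first three lower bounds are slightly improved in~\cite{LZ}.}
\label{tab:summary}
\end{table}

\end{document}
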